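# The asymptotic Plateau problem in hyperbolic space for general curvature functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be any concave elliptic curvature function on any admissible cone, and let $\sigma\in(0,1)$. We prove that every mean-convex $C^2$ boundary and every strictly star-shaped $C^1$ boundary at infinity is spanned by a smooth complete hypersurface of $\mathbb H^{n+1}$ with $f(\kappa)=\sigma$. The first statement was conjectured by Guan and Spruck. For an arbitrary boundary we construct a canonical weak solution and prove that it is smooth outside the convex hull of the boundary. An example shows that singularities can occur on the convex hull.

## 1. Introduction

Let $n\ge2$, let $\mathbb H=\mathbb H^{n+1}$, and let $\mathbb S^n$ be its ideal boundary. In the half-space model we write $X=(x,x_{n+1})$ and $\mathbb S^n=\mathbb R^n\cup\{\infty\}$. Let $K\subset\mathbb R^n$ be an open symmetric convex cone containing the positive cone $K^+$. Throughout, $f\in C^\infty(K)\cap C(\overline K)$ is symmetric, concave and homogeneous of degree one, with
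$$f>0\ \text{ and }\ f_i>0\ \text{ in }K,\qquad f=0\ \text{ on }\partial K,\qquad f(\mathbf 1)=1,$$
where $\mathbf 1=(1,\dots,1)$. We write $H_k$ for the normalized elementary symmetric functions.

Given $\sigma\in(0,1)$ and $\Gamma=\partial\Omega\subset\mathbb S^n$, the asymptotic Plateau problem asks for a complete hypersurface $\Sigma$ with
$$\kappa[\Sigma]\in K,\qquad f(\kappa[\Sigma])=\sigma,\qquad \partial_\infty\Sigma=\Gamma. \tag{1.1}$$

### Previous results

For $f=H_1$, geometric measure theory gives solutions for general boundaries [1, 20], and smooth graphs exist for mean-convex and star-shaped domains [14, 9]. For $K=K^+$, Guan, Spruck and Xiao [11] solved (1.1) for all $f$, all $\sigma$, and all bounded domains with a uniform exterior ball condition.

For a general cone, Guan and Spruck [10] solved (1.1) when $\Omega$ is smooth and mean-convex, $f$ satisfies an additional growth condition, and $\sigma>\sigma_0\approx0.3703$. They conjectured that their theorem holds for all $\sigma\in(0,1)$. Xiao [23] lowered the threshold to about $0.146$.

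The full range has since been reached for particular functions, using algebraic inequalities special to each:

- $H_{n-1}$, by Lu [12];
- $H_2$, $H_{n-2}$ and $H_k/H_{k-1}$, by Wang (see [21] and the references there);
- all $H_k$, by Mei and Yan [13] (see also [21]);
- the product of the $p$-fold sums of principal curvatures, by Shi and Sui [17].

To my knowledge the conjecture has remained open for general $f$, and no existence theorem for general $(f,K)$ was known without mean convexity.

### New results

The first theorem proves the conjecture, and also removes the growth condition.

**Theorem 1.** *Let $\Omega\subset\mathbb R^n$ be a bounded $C^2$ domain whose boundary has nonnegative mean curvature. For every $f$ and every $\sigma\in(0,1)$ there is a unique $u\in C^2(\Omega)\cap C(\overline\Omega)$, positive in $\Omega$ and zero on $\partial\Omega$, whose upward oriented graph solves (1.1). Moreover $u\in C^\infty(\Omega)\cap C^1(\overline\Omega)$, $u^2\in C^{1,1}(\overline\Omega)$, and*
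$$\sqrt{1+|Du|^2}\le 1/\sigma\ \text{ with equality on }\partial\Omega,\qquad |\kappa|+u|D^2u|\le C(n,\sigma,\Omega).$$

Now let $\Omega\subset\mathbb S^n$ be any nonempty proper open set that equals the interior of its closure. Put $\Gamma=\partial\Omega$ and $\Lambda=\mathbb S^n\setminus\Omega$. Let $\mathcal C\subset\mathbb H$ be the convex hull of $\Lambda$. Let $\mathcal D\subset\mathcal C$ be the union of all closed half-spaces whose ideal boundary lies in $\Lambda$. Define the *width*
$$\mathrm w(\Omega)=\sup_{p\in\mathcal C}\operatorname{dist}(p,\mathcal D).$$

A closed set $E\subset\mathbb H$ *spans* $\Omega$ if $\partial_\infty E=\Lambda$ and $\partial_\infty(\mathbb H\setminus E)=\overline\Omega$. Then $\Sigma=\partial E$ has ideal boundary $\Gamma$. A point of $\Sigma$ is *regular* if near it $E$ is a domain with smooth boundary, and *singular* otherwise. Curvatures are taken with respect to the normal $N$ pointing into $E$. Weak solutions are viscosity solutions, as defined in §2. At regular points they solve the equation classically.

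**Theorem 2.** *For every $f$, every $\sigma\in(0,1)$ and every such $\Omega$, there is a weak solution $E$ spanning $\Omega$, invariant under all isometries that preserve $\Omega$, whose boundary $\Sigma$ has the following properties.*

**(a)** *$\Sigma$ is regular outside $\mathcal C$, with $|\kappa|\le C(n,\sigma,d)$ wherever $\operatorname{dist}(\cdot,\mathcal C)\ge d>0$. The singular set lies in the convex hull of $\Gamma$.*

**(b)** *If $\Gamma$ is a $C^1$ hypersurface, the singular set is compact.*

**(c)** *$\Sigma$ is a smooth, complete, properly embedded solution of (1.1) with bounded principal curvatures in each of these cases:*

1. *$\Omega$ is as in Theorem 1;*
2. *$\Omega=\{r\omega:\omega\in\mathbb S^{n-1},\ 0\le r<\varrho(\omega)\}$ with $\varrho$ positive and $C^1$;*
3. *$\sigma>\tanh \mathrm w(\Omega)$.*

*In case 2, $E$ is the only solution with $C^2$ boundary that spans $\Omega$.*

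Case 3 requires no smoothness, convexity or topological hypothesis. The width of a bounded $\Omega\subset\mathbb R^n$ is finite if every ball $B_h(\xi)$ with $\xi\notin\Omega$ contains a ball of radius $ch$ disjoint from $\Omega$. Indeed, if $(x,h)\in\mathcal C$, then some $\xi\notin\Omega$ has $|\xi-x|\le h$. This covers all Lipschitz domains and all quasidiscs.

**Theorem 3.** *Let $K=K^+$ and $f=H_1^{3/4}H_n^{1/(4n)}$. For $0<\tau\le1$ let $\Omega_\tau\subset\mathbb R^n$ be the union of the two balls of radius $\sqrt{1+\tau^2}$ centered at $\pm\tau e_1$. Then $\tanh\mathrm w(\Omega_\tau)\le\tau$. There is $c(n)>0$ such that for $\sigma<c(n)\tau$ no solution with $C^2$ boundary spans $\Omega_\tau$.*

So the singular set in Theorem 2 can be nonempty. In case 2, $C^1$ cannot be weakened to Lipschitz. In case 3, the threshold is optimal up to a constant factor as $\mathrm w\to0$. We do not estimate the size of the singular set in general.

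### Method

The work on general cones cited above seeks one maximum principle for the curvature that is uniform on the whole hypersurface. We use two separate estimates instead.

- Outside $\mathcal C$, totally geodesic hyperplanes cut compact caps off the solution, and a Pogorelov estimate holds on each cap.
- Since $\sigma>0$, a solution with $C^1$ ideal boundary stays away from $\mathcal C$ near infinity. What remains is compact, and there a convex weight absorbs the terms caused by the negative ambient curvature.

The solution is a maximal set in Perron's method. Maximality gives all the gradient bounds, so no boundary estimates are needed.

The computation in §5 adapts that of Sheng, Urbas and Wang [16]. Sui and Sun [18] used a Pogorelov estimate for a related problem under subsolution hypotheses. Our $\sigma$-sets are modeled on White's $(m,h)$-sets [22], and Clarke and Smith [5] used Perron's method for Gauss curvature. Lemma 4.1 is a form of Alexandrov reflection; compare [4].

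## 2. The maximal solution

### A normal form

Concavity and symmetry give $f\le H_1$ on $K$. Hence for each $\kappa\in\mathbb R^n$ the set $\{s:\kappa+s\mathbf 1\in K\}$ is a half-line, on which $f$ increases from $0$ to $\infty$. Define $\phi:\mathbb R^n\to\mathbb R$ by
$$f\big(\kappa+(\sigma-\phi(\kappa))\mathbf 1\big)=\sigma .$$
Then $\phi(\kappa)=\sigma$ if and only if $\kappa\in K$ and $f(\kappa)=\sigma$. The implicit function theorem gives $\phi_i=f_i/\sum_j f_j$. Using the convexity of $\{f\ge\sigma\}$ and Euler's identity, we get
$$\begin{gathered}\phi\text{ is smooth, symmetric and concave},\qquad \phi_i>0,\qquad \phi(0)=0,\\ \phi(\kappa+s\mathbf 1)=\phi(\kappa)+s,\qquad \textstyle\sum\phi_i\kappa_i\ge\phi-\sigma .\end{gathered}\tag{2.1}$$
Sections 2–6 apply to any pair $(\phi,\sigma)$ that satisfies (2.1) with $0<\sigma<1$. It follows from (2.1) that
$$\textstyle\sum\phi_i=1,\qquad \sum\phi_i\kappa_i\le\phi\le H_1,\qquad \phi(\lambda\kappa)\le\lambda\phi(\kappa)\quad(\lambda\ge1). \tag{2.2}$$
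Let $\Phi$ be the corresponding smooth concave function of symmetric matrices.

In the half-space model, a hypersurface with Euclidean unit normal $\nu$ and Euclidean principal curvatures $k$ has
$$\kappa=x_{n+1}k+\nu^{n+1}\mathbf 1,\qquad\text{so}\qquad \phi(\kappa)=\phi(x_{n+1}k)+\nu^{n+1}. \tag{2.3}$$

### Weak solutions

Write $\bar g$ and $\bar\nabla$ for the metric and connection of $\mathbb H$. A *test function* at $p$ is a smooth function $\psi$ near $p$ with $d\psi(p)\ne0$. Let $\kappa[\psi]$ denote the eigenvalues of $\bar\nabla^2\psi/|d\psi|$ on $\ker d\psi$. These are the principal curvatures of the level sets for the normal $-\bar\nabla\psi/|d\psi|$.

A closed set $A\subset\mathbb H$ is a *$\sigma$-set* if $\phi(\kappa[\psi](p))\le\sigma$ whenever $\psi$ is a test function at $p\in A$ and $\psi|_A$ has a local maximum at $p$.

A $\sigma$-set $A$ is a *weak solution* if also $\phi(\kappa[\psi](p))\ge\sigma$ whenever a test function, restricted to $\overline{\mathbb H\setminus A}$, has a local minimum at $p$.

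A closed domain with $C^2$ boundary is a $\sigma$-set exactly when $\phi(\kappa)\le\sigma$ on its boundary. It is a weak solution exactly when equality holds.

**Lemma 2.1.** *The closure of any union of $\sigma$-sets is a $\sigma$-set. If $A_j$ is a $\sigma_j$-set for $\phi^j$, with $\sigma_j\to\sigma$ and $\phi^j\to\phi$ locally uniformly, then the set of subsequential limits of points $p_j\in A_j$ is a $\sigma$-set for $\phi$.*

*Proof.* Let $\psi$ have a local maximum at $p$ on the limit set. Subtracting $\operatorname{dist}(\cdot,p)^4$ makes the maximum strict. Choose sets $A_j$ that contain points tending to $p$. The maximum points of $\psi$ on $A_j$ in a small closed ball about $p$ converge to $p$. Pass to the limit in the inequalities at those points. ∎

Put $d_\sigma=\operatorname{artanh}\sigma$.

**Lemma 2.2.** *There is a largest $\sigma$-set $E$ with $\partial_\infty E\subset\Lambda$. It is a weak solution, it spans $\Omega$, and*
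$$\{\operatorname{dist}(\cdot,\mathcal D)<d_\sigma\}\subset E\subset\{\operatorname{dist}(\cdot,\mathcal C)\le d_\sigma\}. \tag{2.4}$$
*If an isometry $\gamma$ satisfies $\gamma\Lambda\subset\Lambda$, then $\gamma E\subset E$.*

*Proof.* The signed distance $s$ to a hyperplane has $\kappa[s]=(\tanh s)\mathbf 1$. Let $A$ be a $\sigma$-set with $\partial_\infty A\subset\Lambda$, and let $\Pi=\{s\ge0\}$ be a half-space with $\partial_\infty\Pi\subset\Omega$. Then $A\cap\Pi$ is compact. Testing at a maximum of $s$ gives $s\le d_\sigma$ on $A$.

For $p\notin\mathcal C$, the supremum of $s(p)$ over all such $\Pi$ is $\operatorname{dist}(p,\mathcal C)$. To see this, take the supporting hyperplane at the nearest point of $\mathcal C$ and push it slightly towards $p$. Hence $A\subset\{\operatorname{dist}(\cdot,\mathcal C)\le d_\sigma\}$, a set with ideal boundary $\Lambda$.

By Lemma 2.1, the closure $E$ of the union of all such $A$ is the largest one. The assertion about isometries follows.

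The closed $d_\sigma$-neighborhood of a half-space is a $\sigma$-set. This gives the first inclusion in (2.4). Since $\Lambda$ is the closure of its interior, (2.4) shows that $E$ spans $\Omega$.

Suppose that $\psi|_{\overline{\mathbb H\setminus E}}$ has a local minimum $0$ at $p$, with $\phi(\kappa[\psi](p))<\sigma$. Add $\operatorname{dist}(\cdot,p)^4$ to $\psi$. On a small ball $\overline B_r(p)$ we then have $d\psi\neq0$ and $\phi(\kappa[\psi])<\sigma$, and $\psi\ge\operatorname{dist}(\cdot,p)^4$ outside $E$. Set
$$A=E\cup\big(\overline B_r(p)\cap\{\psi\le r^4/2\}\big).$$
At points of $E$, the set $A$ inherits the defining inequality from $E$. Near its other points it is the smooth domain $\{\psi\le r^4/2\}$. So $A$ is a $\sigma$-set and $A\subset E$. Then $p$ is interior to $E$, a contradiction. ∎

From now on $E$ is this set and $\Sigma=\partial E$.

## 3. Uniformly elliptic approximation

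Put $\bar\sigma=(1+\sigma)/2$. For $0\le t\le(1-\sigma)/6$ define
$$\phi^t=(1-t^2)\phi+t^2H_1,\qquad \sigma^t=\sigma+3t\le\bar\sigma .$$
These pairs satisfy (2.1), and $t^2/n\le\phi^t_i\le1$. Let $E^t$ be the corresponding maximal sets and $\Sigma^t=\partial E^t$. Thus $E^0=E$.

**Lemma 3.1.** *We have $E\subset E^t$. A compact set disjoint from $E$ is disjoint from $E^t$ for small $t$.*

*Proof.* By Lemma 2.1, (2.4) and maximality, every limit of points $p_j\in E^{t_j}$ with $t_j\to0$ lies in $E$. This is the second assertion.

For the first, let $t=\tanh\delta>0$ and $A=\{\operatorname{dist}(\cdot,E)\le\delta\}$. It suffices to show that $A$ is a $\sigma^t$-set for $\phi^t$.

Let $\psi|_A$ have a local maximum at $p$. Let $Y$ be the level set of $\psi$ through $p$, with normal $N$ and curvatures $\kappa=\kappa[\psi](p)$. Since $p$ is not interior to $A$, a nearest point $q\in E$ is at distance $\delta$. As $\overline B_\delta(q)\subset A$, we have $q=\exp_p(\delta N)$ and $\kappa_i\le1/t$. Replacing $\psi$ by $\psi-\varepsilon\operatorname{dist}(\cdot,p)^2$ and letting $\varepsilon\to0$ at the end, we may assume $\kappa_i<1/t$.

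The map $(y,s)\mapsto\exp_y(sN)$, $y\in Y$, is then a diffeomorphism near $(p,\delta)$. It defines a smooth function $s$ near $q$. No point of $Y$ near $p$ is interior to $A$, so $s\ge\delta$ on $E$ near $q$. Testing $E$ with $-s$ gives $\phi(\kappa')\le\sigma$, where
$$\kappa_i'=\frac{\kappa_i-t}{1-t\kappa_i}=\kappa_i+\frac{t(\kappa_i^2-1)}{1-t\kappa_i}\ge\kappa_i-2t .$$
Thus $\phi(\kappa)\le\sigma+2t$. Since $H_1(\kappa)\le1/t$, we get $\phi^t(\kappa)\le\sigma+3t$. ∎

Call a nonzero tangent vector $v$ at $p$ *inward* if, in some half-space model, there is $r>0$ such that for **all** $t$,
$$X\in E^t,\quad |X-p|<r,\quad |v'-v|<r,\quad 0<s<r\quad\Longrightarrow\quad X+sv'\in E^t .$$
The norms here are Euclidean. This is an open condition on $(p,v)$, and it implies $\langle v,N\rangle\ge0$ at regular points. If a continuous vector field $V$ is inward on a compact set, a finite covering gives $\langle V,N\rangle\ge c>0$ at the regular points of $\Sigma^t$ in that set, with $c$ independent of $t$.

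**Lemma 3.2.** *Suppose there is an inward vector at $p$.*

1. *If $t>0$ and $p\in\Sigma^t$, then $p$ is a regular point of $\Sigma^t$.*
2. *If $p\in\Sigma$, and $|\kappa|\le C$ on $\Sigma^t$ in a fixed neighborhood of $p$ for all small $t>0$, then $p$ is a regular point of $\Sigma$ and $|\kappa(p)|\le C$.*

*Proof.* Take Euclidean coordinates whose last axis is the inward direction. In a small box about $p$, each $E^t$ is preserved by translations in a fixed open cone. So it is the epigraph of a function $u^t$ with Lipschitz constant independent of $t$.

By Lemma 2.2 and (2.3), $u^t$ is a viscosity solution of an equation
$$\Phi^t(a\,D^2u\,a)=b .$$
Here $a$ is a positive definite symmetric matrix, and $a$ and $b$ depend smoothly on $(x,u,Du)$. For $t>0$ the equation is concave and uniformly elliptic, so $u^t$ is smooth by Lemma A in the appendix.

In case 2, Lemma 3.1 gives $u^t\to u^0$ uniformly, and the $u^t$ are bounded in $C^2$. On bounded sets of curvatures the $\phi^t$ are uniformly elliptic, independently of $t$. The Evans–Krylov estimate [8, Theorem 17.14] and the Schauder estimates give smooth convergence on a smaller box. ∎

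## 4. Inward directions

Each proof in this section is written for $E$ and applies equally to every $E^t$.

**Lemma 4.1.** *Let $\zeta$ be the hyperbolic sine of the signed distance to a hyperplane, and suppose $\mathcal C\subset\{\zeta\le0\}$. At a point where $\zeta>0$, every vector $v$ with $|v+\bar\nabla\zeta|<\zeta$ is inward. In particular $-d\zeta(N)\ge\zeta$ at regular points of $\Sigma^t\cap\{\zeta>0\}$.*

*Proof.* Let $\Pi$ be a closed half-space with $\partial_\infty\Pi\subset\Omega$, and let $R$ be the reflection in $\partial\Pi$. The set $E\cap\Pi$ is compact, so $A=E\cup R(E\cap\Pi)$ has ideal boundary $\Lambda$.

A point of $A\setminus E$ does not lie on $\partial\Pi$, and near it $A$ coincides with $R(E)$. Hence $A$ is a $\sigma$-set. By maximality,
$$R(E\cap\Pi)\subset E. \tag{4.1}$$

Use the hyperboloid model, and represent ideal points by future null vectors $\xi$. Then $\zeta(X)=\langle X,e\rangle$ for a unit spacelike vector $e$, with $\langle\xi,e\rangle\le0$ for $\xi\in\Lambda$. Also $\bar\nabla\zeta=e+\zeta X$. If $v=-\bar\nabla\zeta+v'$ with $|v'|<\zeta$, then
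$$\langle v,\xi\rangle\ge(\zeta-|v'|)\,|\langle X,\xi\rangle|>0\qquad(\xi\in\Lambda).$$

Consider a curve from $p\in E$ to $q$ whose velocities are all of this form. Then $\langle q-p,\xi\rangle>0$ for every $\xi\in\Lambda$. So the half-space $\Pi=\{X:\langle X,p-q\rangle\ge0\}$ has ideal boundary in $\Omega$. It contains $p$, and its reflection takes $p$ to $q$. By (4.1), $q\in E$.

The condition on the velocity is open, so $v$ is inward. For the last assertion, take $v'=-\lambda N$ and let $\lambda\uparrow\zeta$. ∎

**Lemma 4.2.** *In case 2 of Theorem 2(c), the position vector field $X$ is inward everywhere.*

*Proof.* For all small $b\in\mathbb R^n$, the field $x-b$ points strictly out of $\Omega$ along $\Gamma$. So the dilations $X\mapsto X+s(X-b)$, $s\ge0$, map $\Lambda$ into itself. By Lemma 2.2 they map $E$ into itself. Since $x_{n+1}>0$, the positive multiples of the vectors $X-b$ fill a neighborhood of the vector $X$, locally uniformly in $X$. ∎

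**Lemma 4.3.** *Let $\Omega$ be as in Theorem 1. Put $m=\sqrt{1-\sigma^2}/\sigma$, $P=\{(v',v_{n+1}):v_{n+1}\ge m|v'|\}$ and $\mathrm d(x)=\operatorname{dist}(x,\mathbb R^n\setminus\Omega)$. Then*
$$E+P\subset E,\qquad \{X\in\mathbb H:x_{n+1}\ge m\,\mathrm d(x)\}\subset E .$$
*The field $e_{n+1}$ is inward everywhere, and $\nu^{n+1}\ge\sigma$ at regular points of every $\Sigma^t$.*

*Proof.* Let $\overline E=E\cup(\mathbb R^n\setminus\Omega)$ be the Euclidean closure of $E$, and put $A=(\overline E+P)\cap\mathbb H$. The set $\overline E+P$ is closed and meets $\{x_{n+1}=0\}$ in $\mathbb R^n\setminus\Omega$. So $\partial_\infty A\subset\Lambda$. We show that $A$ is a $\sigma$-set, which gives both inclusions.

Let $\psi|_A$ have a local maximum at $p=q+v$, with $q\in\overline E$ and $v\in P$. Let $\nu=-D\psi/|D\psi|$ and $k$ be the Euclidean normal and curvatures of the level set at $p$. Since $p+P\subset A$, the vector $\nu$ has nonnegative inner product with every vector in $P$. This means $\nu^{n+1}\ge\sigma$.

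*Suppose $q\in E$.* Testing $E$ at $q$ with $\psi(\cdot+v)$ gives $\phi(q_{n+1}k)\le\sigma-\nu^{n+1}\le0$. Since $p_{n+1}\ge q_{n+1}$, (2.2) yields
$$\phi(p_{n+1}k)\le\frac{p_{n+1}}{q_{n+1}}(\sigma-\nu^{n+1})\le\sigma-\nu^{n+1}.$$
By (2.3), this is the required inequality.

*Suppose $q\in\mathbb R^n\setminus\Omega$.* The point $p=(x,p_{n+1})$ is not interior to $A\supset\{x_{n+1}\ge m\,\mathrm d\}$. Hence $q\in\Gamma$ is a nearest point to $x$, and $v=\mathrm d(x)(\mathbf n,m)$, where $\mathbf n$ is the inner normal of $\Omega$ at $q$.

The restrictions of $\psi$ to $\Gamma+v$ and to $p+\mathbb Rv$ have local maxima at $p$. The first order conditions give $\nu=\sigma(-m\mathbf n,1)$. The second order conditions give
$$D^2\psi(v,v)\le0,\qquad \operatorname{tr}_{T_q\Gamma}D^2\psi\le-(n-1)\mathcal H\,D\psi\cdot\mathbf n\le0,$$
where $\mathcal H\ge0$ is the mean curvature of $\Gamma$ at $q$. As $v\perp T_q\Gamma$, we get $\sum k_i\le0$. Hence $\phi(\kappa)\le H_1(\kappa)\le\nu^{n+1}=\sigma$.

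Finally, the cone associated with $\sigma^t$ contains $P$. So $E^t+P\subset E^t$ for all $t$, which gives the last sentence of the lemma. ∎

## 5. Curvature estimates

On a smooth hypersurface with $\phi(\kappa)=\sigma$, choose at a point a principal orthonormal frame $e_i$ with $\kappa_1\ge\dots\ge\kappa_n$. Since $H_1\ge\sigma>0$, we have $\kappa_1>0$ and $|\kappa_i|\le(n-1)\kappa_1$. Put
$$L=\Phi^{ij}\nabla_{ij},\qquad S=\sum\phi_i\kappa_i,\qquad Q=\sum\phi_i\kappa_i^2 .$$
By (2.1) and (2.2), $0\le S\le\sigma$ and $\sum\phi_i|\kappa_i|\le\sqrt Q$.

If an ambient function $\chi$ satisfies $\bar\nabla^2\chi=\chi\bar g$, then
$$L\chi=\chi+S\,d\chi(N). \tag{5.1}$$
For a vector field $V$ put $\theta=\langle V,N\rangle$. Then $\theta_i=\langle\bar\nabla_{e_i}V,N\rangle-\kappa_i\langle V,e_i\rangle$. Differentiating again, and using the Codazzi equations and $\sum_i\phi_ih_{iij}=0$, gives
$$L\theta=-Q\theta+\sum\phi_i\langle\bar\nabla^2_{e_i,e_i}V,N\rangle+S\langle\bar\nabla_NV,N\rangle-2\sum\phi_i\kappa_i\langle\bar\nabla_{e_i}V,e_i\rangle. \tag{5.2}$$
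We also use the Simons-type identity and the Andrews–Gerhardt inequality, both recorded in [11, §3]:
$$\sum\phi_ih_{11ii}=-\Phi^{ij,rs}h_{ij1}h_{rs1}+S(1+\kappa_1^2)-\kappa_1(1+Q), \tag{5.3}$$
$$-\Phi^{ij,rs}h_{ij1}h_{rs1}\ge2\sum_{\kappa_i<\kappa_1}\frac{\phi_i-\phi_1}{\kappa_1-\kappa_i}\,h_{11i}^2. \tag{5.4}$$
Each term of the last sum is nonnegative.

**Proposition 5.1.** *Given $M\ge2$ and $\bar\sigma<1$, there are constants $\alpha,\beta,C_*\ge1$, depending only on $n,M,\bar\sigma$, with the following property.*

*Consider a smooth solution for any pair $(\phi,\sigma)$ satisfying (2.1) with $0<\sigma\le\bar\sigma$. Let $\rho=\cosh\operatorname{dist}(o,\cdot)$ for some $o\in\mathbb H$. Let $\eta$ be either the constant $1$ or the hyperbolic sine of the signed distance to a hyperplane. Suppose that*
$$W=\frac{\eta^\beta e^{\alpha\rho}\kappa_1}{\theta-1}$$
*has a local maximum at a point where $\eta>0$, $\theta\ge2$, and*
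$$\rho\le M,\qquad \eta+|\bar\nabla\eta|\le M,\qquad |V|+|\bar\nabla V|+|\bar\nabla^2V|\le M .$$
*Then $\eta\kappa_1\le C_*$ at that point.*

*Proof.* Extend $e_1$ by parallel transport along radial geodesics and replace $\kappa_1$ by $h_{11}$. The local maximum persists. Put
$$a_i=\frac{h_{11i}}{\kappa_1},\qquad b_i=\frac{\theta_i}{\theta-1},\qquad c_i=\frac{\eta_i}{\eta},\qquad T=-\frac{\Phi^{ij,rs}h_{ij1}h_{rs1}}{\kappa_1}.$$
The first order condition is
$$a_i=b_i-\beta c_i-\alpha\rho_i. \tag{5.5}$$

By (5.1), $L\eta\ge-MS$ and $L\rho\ge1-\bar\sigma$. Let $\mu=1/(4M)$ and $C_0=2M+M^2/\mu$. By (5.2),
$$-\frac{L\theta}{\theta-1}\ge(1+4\mu)Q-2M-2M\sqrt Q\ge(1+3\mu)Q-C_0 .$$
Choose $\alpha=(C_0+3)/(1-\bar\sigma)$ and $\beta=3\alpha^2M^2\ge6$. Then $L\log W\le0$ and (5.3) give
$$0\ge S\Big(\kappa_1-\frac{\beta M}{\eta}\Big)+3\mu Q+2+T+\sum\phi_i\,(b_i^2-a_i^2-\beta c_i^2). \tag{5.6}$$
Let $I=\{i:\phi_i>8\phi_1\text{ and }\kappa_i\ge-\kappa_1/6\}$.

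*Indices in $I$.* By (5.4),
$$T\ge2\cdot\tfrac78\cdot\tfrac67\sum_I\phi_ia_i^2=\tfrac32\sum_I\phi_ia_i^2 .$$
By (5.5),
$$\beta c_i^2\le\tfrac3\beta(a_i^2+b_i^2+\alpha^2M^2)\le\tfrac12a_i^2+b_i^2+1 .$$
Therefore
$$T+\sum_I\phi_i(b_i^2-a_i^2-\beta c_i^2)\ge-1. \tag{5.7}$$

*Indices not in $I$.* Either $\phi_i\le8\phi_1$ or $\kappa_1^2\le36\kappa_i^2$. In both cases $\phi_i\le36Q/\kappa_1^2$. Also $b_i^2\le M^2(1+\kappa_i^2)$. With $\varepsilon=\mu/M^2$, (5.5) gives
$$a_i^2\le(1+\varepsilon)b_i^2+(1+\varepsilon^{-1})(\beta c_i+\alpha\rho_i)^2 .$$
Since $|c_i|\le M/\eta$ and $|\rho_i|\le M^2/\eta$, there is $C_1=C_1(n,M,\bar\sigma)$ with
$$\sum_{i\notin I}\phi_i(b_i^2-a_i^2-\beta c_i^2)\ge-\mu(1+Q)-\frac{C_1Q}{(\eta\kappa_1)^2}. \tag{5.8}$$

Combining (5.6)–(5.8),
$$0\ge S\Big(\kappa_1-\frac{\beta M}{\eta}\Big)+\Big(2\mu-\frac{C_1}{(\eta\kappa_1)^2}\Big)Q+1-\mu .$$
As $S\ge0$, this forces $\eta\kappa_1\le\max\{\beta M,\sqrt{C_1/(2\mu)}\}$. ∎

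**Proposition 5.2.** *For $t>0$, $\Sigma^t$ is regular outside $\mathcal C$. It satisfies $|\kappa|\le C(n,\sigma,d)$ wherever $\operatorname{dist}(\cdot,\mathcal C)\ge d>0$.*

*Proof.* Regularity follows from Lemmas 4.1 and 3.2. Let $p\in\Sigma^t$ with $\operatorname{dist}(p,\mathcal C)\ge d$. Since $\mathcal C$ is convex, there is a half-space model in which $p=(0,e^{-d})$ and $\mathcal C\subset\{|X|\ge1\}$. With $r=e^{-d/2}$, put
$$\zeta=\frac{1-|X|^2}{2x_{n+1}},\qquad \eta=\frac{r^2-|X|^2}{2r\,x_{n+1}} .$$
These are the hyperbolic sines of the signed distances to $\{|X|=1\}$ and $\{|X|=r\}$.

By (2.4), the cap $\Sigma^t\cap\{\eta\ge0\}$ lies in
$$B=\{\eta\ge0,\ \zeta\le\sinh d_{\bar\sigma}\}.$$
This is a compact set that depends only on $d$ and $\sigma$. On $B$ we have $\zeta\ge\sinh(d/2)$. So by Lemma 4.1, the field $V=-2\bar\nabla\zeta/\sinh(d/2)$ has $\theta\ge2$ on the cap.

Take $o=p$. The bounds in Proposition 5.1 hold on $B$ with $M=M(n,\sigma,d)$. The function $W$ vanishes where $\eta=0$, so its maximum over the cap is a local maximum. Hence $W(p)\le M^{\beta-1}e^{\alpha M}C_*$. Since $\eta(p)=\sinh(d/2)$, this bounds $\kappa_1(p)$. ∎

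## 6. Proofs of Theorems 1 and 2

**Lemma 6.1.** *If $\Gamma$ is $C^1$, then the set*
$$Z=\{p:\operatorname{dist}(p,\mathcal C)\le d_\sigma/2,\ \operatorname{dist}(p,\mathcal D)\ge d_\sigma\}$$
*is compact.*

*Proof.* Otherwise, in a suitable half-space model, there are points $p_j=(x_j,h_j)\in Z$ with $x_j$ convergent and $h_j\to0$. Apply the isometries $X\mapsto(X-x_j)/h_j$, which take $p_j$ to $(0,1)$.

Since $\Gamma$ is $C^1$, a subsequence of the rescaled domains converges to a set $U$ that is an open half-space, all of $\mathbb R^n$, or empty. This means that compact subsets of $U$ eventually lie in the rescaled $\Omega$, and compact subsets of $\mathbb R^n\setminus\overline U$ eventually lie in the rescaled $\Lambda$.

Let $s$ be the signed distance from $(0,1)$ to the vertical hyperplane over $\partial U$, positive on the side of $U$. Set $s=\infty$ if $U=\mathbb R^n$ and $s=-\infty$ if $U$ is empty. Exhausting the two sides by round balls gives
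$$\liminf\operatorname{dist}(p_j,\mathcal C)\ge s,\qquad \limsup\operatorname{dist}(p_j,\mathcal D)\le\max(s,0).$$
So $s\le d_\sigma/2$ and $s\ge d_\sigma$. This is impossible because $d_\sigma>0$. ∎

**Lemma 6.2.** *Let $\Omega=\{r\omega:0\le r<\varrho(\omega)\}$ with $\varrho$ positive and continuous. Let $A,B\subset\mathbb H$ be closed, with $\partial_\infty A\subset\Lambda$ and $\partial_\infty(\mathbb H\setminus B)\subset\overline\Omega$. Then either $A\subset B$, or there is $\lambda>1$ such that $\lambda A\subset B$ and $\lambda A\cap\partial B$ is nonempty and compact.*

*Proof.* We have $\lambda A\subset B$ for large $\lambda$. Take the least $\lambda\ge1$ with this property, and suppose $\lambda>1$. Then $\lambda\Lambda\cap\overline\Omega=\emptyset$. So the closures of $\lambda A$ and $\mathbb H\setminus B$ in $\mathbb H\cup\mathbb S^n$ meet exactly in $\lambda A\cap\partial B$, which is therefore compact. If it were empty, $\lambda$ could be decreased. ∎

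### Proof of Theorem 2

Lemma 2.2 provides $E$ and its invariance.

**(a)** Regularity outside $\mathcal C$ and the curvature bound follow from Lemma 4.1, Proposition 5.2 and Lemma 3.2. By (2.4), singular points therefore lie in $\mathcal C\setminus\mathcal D$.

A point outside the convex hull of $\Gamma$ lies in a closed half-space whose ideal boundary misses $\Gamma$. That ideal boundary lies in $\Omega$ or in $\Lambda$. So the point lies outside $\mathcal C$ or in $\mathcal D$, and it is not singular.

**(b)** The singular set is closed, and it lies in $Z$ by (a) and (2.4). Apply Lemma 6.1.

**(c)** In case 3, (2.4) gives $\operatorname{dist}(\cdot,\mathcal C)\ge d_\sigma-\mathrm w(\Omega)>0$ on $\Sigma$, and (a) applies.

In cases 1 and 2, Lemmas 4.3 and 4.2 give a smooth vector field $V$ that is inward everywhere. So $\Sigma^t$ is smooth for $t>0$. By (2.4), the set
$$\Sigma^t_0=\Sigma^t\cap\{\operatorname{dist}(\cdot,\mathcal C)\le d_\sigma/2\}$$
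lies in the fixed compact set $Z$. Multiply $V$ by a constant so that $\theta\ge2$ on every $\Sigma_0^t$. Take $\eta=1$, fix $o$, and choose $M$ so that the bounds in Proposition 5.1 hold on $Z$.

Consider a maximum point of $W$ on $\Sigma_0^t$. If its distance from $\mathcal C$ equals $d_\sigma/2$, then Proposition 5.2 bounds $\kappa_1$ there. Otherwise it is a local maximum, and Proposition 5.1 bounds $\kappa_1$ there. Thus $\kappa_1$ is bounded on $\Sigma_0^t$, independently of $t$.

Proposition 5.2 covers the rest of $\Sigma^t$. By Lemma 3.2, $\Sigma$ is smooth with bounded curvature. It is closed in $\mathbb H$, hence properly embedded and complete.

For uniqueness in case 2, let $E'$ be a solution with $C^2$ boundary spanning $\Omega$. By maximality, $E'\subset E$. Suppose $E\not\subset E'$. By Lemma 6.2, some $\lambda E\subset E'$ touches $\partial E'$ in a nonempty compact set. By the strong maximum principle this set is open in $\lambda\Sigma$. So $\Sigma$ has a compact component.

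At a point of that component farthest from a fixed point, either all $\kappa_i>1$ or all $\kappa_i<-1$. This contradicts $\phi(\kappa)=\sigma$. ∎

### Proof of Theorem 1

By Lemma 4.3 and (2.4), $E=\{x_{n+1}\ge u(x)\}$, where $u$ is $m$-Lipschitz, $u>0$ in $\Omega$, and $0\le u\le m\,\mathrm d$. Note that $\sqrt{1+m^2}=1/\sigma$.

By Theorem 2(c), $u$ is smooth in $\Omega$ and $\kappa$ is bounded. The bound does not depend on $f$, because neither $Z$ nor the estimate $\nu^{n+1}\ge\sigma$ does. By (2.3), $u|D^2u|\le C$. Hence $u^2\in C^{1,1}(\overline\Omega)$.

*Boundary behavior.* Let $r$ be a uniform interior ball radius. For $x$ near $\Gamma$, take the interior ball of radius $r$ tangent at the boundary point nearest to $x$. Since $\sinh d_\sigma=1/m$, (2.4) gives
$$\frac{r^2-(r-\mathrm d)^2-u^2}{2ru}\le\frac1m .$$
Together with $u\le m\,\mathrm d$, this yields $u-m\,\mathrm d=O(\mathrm d^2)$. Also $D^2(u-m\,\mathrm d)=O(1/\mathrm d)$. Interpolation on balls of radius $\mathrm d^{3/2}$ gives $D(u-m\,\mathrm d)=O(\mathrm d^{1/2})$. So $u\in C^1(\overline\Omega)$ and $|Du|=m$ on $\Gamma$.

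*Uniqueness.* We first show that $\nu^{n+1}>\sigma$, by a computation from [11, §2]. Take $\chi=1/x_{n+1}$ and $V=-\bar\nabla\chi$, so that $\theta=\nu^{n+1}\chi$. By (5.1) and (5.2),
$$L\chi=\chi-S\theta,\qquad L\theta=S\chi-Q\theta .$$
Since $Q\ge S^2$,
$$L(\sigma\chi-\theta)\ge(\sigma-S)(\chi-S\theta)\ge0 .$$
The function $\sigma\chi-\theta$ is nonpositive, and it is negative at a maximum of $u$. By the strong maximum principle, $\nu^{n+1}>\sigma$ everywhere.

Let $v$ be another solution, extended by zero. Its epigraph is a $\sigma$-set, so $v\ge u$. Suppose $v-u$ has a positive maximum. At that point $Dv=Du$ and $D^2v\le D^2u$. By (2.2) and (2.3),
$$\sigma-\nu^{n+1}=\phi(v\,k[v])\le\phi(v\,k[u])\le\frac vu\,\phi(u\,k[u])=\frac vu(\sigma-\nu^{n+1}).$$
This is impossible, since $v/u>1$ and $\sigma-\nu^{n+1}<0$. ∎

## 7. Proof of Theorem 3

Put $y=x_1/x_{n+1}$ and $z=(|X|^2-1)/(2x_{n+1})$. These are two spacelike coordinates of the hyperboloid model. Thus
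$$\bar\nabla^2y=y\bar g,\quad \bar\nabla^2z=z\bar g,\quad |dy|^2=1+y^2,\quad |dz|^2=1+z^2,\quad \langle dy,dz\rangle=yz .$$
The domain $\Omega_\tau=\{|x|^2-1<2\tau|x_1|\}$ is a radial graph with Lipschitz $\varrho$. Its hull is the wedge $\mathcal C=\{z\ge\tau|y|\}$, with edge $J=\{y=z=0\}$.

*The width.* Let $R=\tau+\sqrt{1+\tau^2}$, so that $\{|X|\ge R\}\subset\mathcal D$. An isometry preserving $y$ and $z$ moves any given point into the plane $x_2=\dots=x_n=0$. In that plane, $\mathcal C\cap\{|X|\le R\}$ is the triangle with vertex $(0,1)$ and ideal vertices $\pm R$. By convexity, it lies within distance $\log R$ of $\{|X|\ge R\}$. So $\tanh\mathrm w\le\sinh\log R=\tau$.

*A barrier with an edge.* Put
$$g(y)=\frac\tau2|y|\Big(1+\sqrt{\tfrac{|y|}{1+|y|}}\Big),\qquad B=\{z\ge g(y)\}.$$
Then $\mathcal C\subset B\subset\{z\ge\tau|y|/2\}$. The last set is a wedge of angle less than $\pi$. So a closed domain with $C^1$ boundary that lies in $B$ cannot meet $J$.

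For $y>0$ we have $0<g'\le\tau$ and
$$q:=yg'-g=\frac\tau4\Big(\frac y{1+y}\Big)^{3/2},\qquad g''=\frac{3\tau}8\,y^{-1/2}(1+y)^{-5/2}.$$
Along $\partial B$, the function $\psi=g(y)-z$ satisfies
$$\bar\nabla^2\psi=g''dy^2+q\bar g,\qquad G^2:=|d\psi|^2=1+g'^2+q^2\le4 .$$
Hence
$$\kappa_2=\dots=\kappa_n=\frac qG,\qquad \kappa_1=\frac qG+\frac{g''(1+y^2+z^2)}{G^3}.$$
For $0<y\le1$ this gives $\kappa_1\ge c\tau y^{-1/2}$ and $\kappa_2\ge c\tau y^{3/2}$. For $y\ge1$ both are at least $c\tau$. By symmetry in $y$,
$$f(\kappa)\ge(\kappa_1/n)^{3/4}\kappa_2^{1/4}\ge c(n)\tau\qquad\text{on }\partial B\setminus J .$$

*Nonexistence.* Let $\sigma<c(n)\tau$, and suppose that a solution $E'$ with $C^2$ boundary spans $\Omega_\tau$. A dilate $\lambda E'\subset B$ cannot touch $\partial B$ on $J$. It cannot touch elsewhere either, since comparison of curvatures would give $\sigma\ge c(n)\tau$. By Lemma 6.2, $E'\subset B$. Hence $E'\cap J=\emptyset$.

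On the other hand, $K=K^+$, so $E'$ is locally convex and each of its components is convex. The interior of $\Lambda$ is connected, and $E'$ contains a neighborhood in $\mathbb H$ of each of its points. So one component of $E'$ has all of $\Lambda$ in its ideal boundary. That component contains $\mathcal C\supset J$, a contradiction. ∎

## Appendix. Lipschitz solutions of uniformly elliptic equations

Results of this type are known [3, 19]. We include a derivation from the standard theory in [2, 6]. Step 2 is the weak Bernstein method of Barles [7].

**Lemma A.** *Let $\Phi$ be smooth, concave and uniformly elliptic on symmetric matrices, with $\Phi(0)=0$. Let $a$ and $b$ be smooth functions of $(x,u,Du)$, with $a$ symmetric positive definite and $b$ scalar. Then every Lipschitz viscosity solution of $\Phi(a\,D^2u\,a)=b$ is smooth.*

*Proof.* It suffices to prove $u\in C^{1,\gamma}_{\rm loc}$ for some $\gamma>0$. Then $a$ and $b$ are Hölder functions of $x$, so $D^2u$ is Hölder by [2, Theorems 6.6 and 8.1], and Schauder theory applies.

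Work locally and substitute $u(x)$ into $a$ and $b$. Test functions have gradient at most $\operatorname{Lip}u$ at contact points. So we may assume that $a(x,p)$, $a(x,p)^{-1}$ and $b(x,p)$ are bounded and globally Lipschitz.

**Step 1: $u$ is $C^{1,\gamma}$ near each point of differentiability.** We use improvement of flatness; compare [15]. We claim there are $\varepsilon_0,\mu\in(0,\frac14)$ with the following property. If $|u-\ell|\le\varepsilon r$ on $B_r(y)$, with $\ell$ affine, $\varepsilon\le\varepsilon_0$ and $r\le\varepsilon^2$, then $|u-\ell'|\le\frac\varepsilon2\mu r$ on $B_{\mu r}(y)$ for some affine $\ell'$.

If not, take counterexamples with $\varepsilon_j\to0$. The functions $u_j(x)=(u-\ell_j)(y_j+r_jx)/(\varepsilon_jr_j)$ satisfy $|u_j|\le1$ and $\Phi_j(a_jD^2u_j\,a_j)=O(\varepsilon_j)$ in $B_1$, where
$$\Phi_j(A)=\frac{r_j}{\varepsilon_j}\Phi\Big(\frac{\varepsilon_j}{r_j}A\Big),\qquad a_j=a(y_j+r_jx,\ D\ell_j+\varepsilon_jDu_j).$$
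By the Krylov–Safonov estimate, a subsequence converges locally uniformly to a solution of a uniformly elliptic equation $F(D^2u_\infty)=0$ with $F(0)=0$. Its interior $C^{1,\gamma}$ estimate [2, Corollary 5.7] gives a contradiction, provided $\mu$ was fixed small enough.

Near a point of differentiability, the hypothesis of the claim holds at every center $y$, with $\varepsilon=\varepsilon_0$ and one fixed $r$. Iteration completes Step 1.

**Step 2: an inequality for the local Lipschitz constant.** Fix $\xi\in\mathbb R^n$ with $|\xi|=\operatorname{Lip}u+1$. Put $v=u-\xi\cdot x$, which solves an equation of the same form. Define
$$w(x)=\lim_{r\to0}\operatorname{Lip}(v|_{B_r(x)}).$$
This function is bounded, upper semicontinuous and at least $1$. We claim that, for a suitable Pucci operator $\mathcal M^+$,
$$\mathcal M^+(D^2w)+C(1+|Dw|^2)\ge0 \tag{A.1}$$
in the viscosity sense.

Let $\varphi$ touch $w$ strictly from above at the center $x_0$ of a closed ball $B$. Maximize
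$$v(x)-v(y)-(\varphi(x)-1/j)|x-y|-j|x-y|^2$$
over $B\times B$. The maximum is positive. So at a maximum point $(x,y)$, the distance $r=|x-y|$ satisfies $0<jr\le\operatorname{Lip}v$. Any limit $\bar x$ of these points as $j\to\infty$ has $w(\bar x)\ge\varphi(\bar x)$, so $\bar x=x_0$.

The theorem on sums [6, Theorem 3.2] gives a limiting superjet $(p,A)$ of $v$ at $x$ and a limiting subjet $(p',A')$ at $y$. They satisfy $p-p'=rD\varphi(x)$ and, for all vectors $e,e'$,
$$Ae\cdot e-A'e'\cdot e'\le rD^2\varphi(e,e)+2|D\varphi||e||e-e'|+\frac Cr|e-e'|^2+r(|e|^2+|e'|^2).$$
Write $a=a(x,p)$ and $a'=a(y,p')$, and define $b,b'$ likewise. Then $|a-a'|+|b-b'|\le Cr(1+|D\varphi|)$. Taking $e=a\omega$ and $e'=a'\omega$ for unit vectors $\omega$, we get
$$aAa-a'A'a'\le r\,aD^2\varphi\,a+Cr(1+|D\varphi|^2)\,\mathrm{Id}.$$
Now subtract $\Phi(a'A'a')\le b'$ from $\Phi(aAa)\ge b$, divide by $r$, and let $j\to\infty$. This proves (A.1).

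**Step 3: $u$ is differentiable everywhere.** By (A.1), $\tilde w=e^{\lambda w}$ satisfies $\mathcal M^+(D^2\tilde w)\ge-C$ for large $\lambda$. Fix $x_0$. Apply the weak Harnack inequality [2, Theorem 4.8], which extends to semicontinuous functions by inf-convolution, to
$$\sup_{B_r(x_0)}\tilde w-\tilde w .$$
The value of this function at $x_0$ tends to $0$ as $r\to0$. It follows that $w$ has approximate limit $w(x_0)$ at $x_0$.

By Rademacher's theorem and Step 1, $w=|Du-\xi|$ almost everywhere. Since $|Du+\xi|^2-|Du-\xi|^2=4\,\xi\cdot Du$, the gradient $Du$ has an approximate limit at every point. A Lipschitz function with this property is differentiable everywhere. Step 1 now finishes the proof. ∎
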